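\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\tv}{\tilde v}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
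\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{On the Continuum Rate of Dispersion\\ for Finite-Range Lattice Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em We construct finite-range operators on $\Z^d$, arbitrarily close to the
difference Laplacian, whose unitary groups decay from $l^1$ to $l^\infty$
exactly as $|t|^{-d/2}$. The same rate is attained by a weighted Laplacian with
five points in each direction. This gives a conservative difference scheme that
satisfies the Strichartz estimates of the Schr\"odinger equation uniformly in
the mesh size.}
\end{abstract}

{\em Keywords}: lattice Schr\"odinger equation, dispersive estimate, band matrix,
Riemann surface, Strichartz estimates, continuum limit.

{\em 2020 Mathematics Subject Classification}: 47B39, 35Q41, 14H70, 65M06.

\section{Introduction}

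This paper concerns the lattice Schr\"odinger equation
\begin{equation}\label{eq}
 i\dot\psi(x,t)=\bH\psi(x,t):=\sum_{y\in\Z^d}\bH(x,y)\psi(y,t),
 \qquad x\in\Z^d,\quad t\in\R .
\end{equation}
Here $\bH$ is a bounded real symmetric matrix of {\em finite range}: for some $r$
we have $\bH(x,y)=0$ whenever $|x-y|>r$. We write
$\|A\|_{1,\infty}=\sup_{x,y}|A(x,y)|$ for the norm of an operator from $l^1$ to
$l^\infty$.

For the difference Laplacian, $\bH=-\Delta$, the norm $\|e^{-it\bH}\|_{1,\infty}$
decays as $|t|^{-d/3}$ (see \cite{SK}), while the rate in $\R^d$ is $|t|^{-d/2}$.
The loss is caused by the inflection points of the symbol $2-2\cos k$. Every
smooth periodic function has an inflection point, so a longer stencil with
constant coefficients does not remove the obstacle. The problem is whether a
finite range always forces a loss, or whether the continuum estimate
\begin{equation}\label{main}
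 \|e^{-it\bH}\|_{1,\infty}\le C|t|^{-d/2},\qquad t\ne0,
\end{equation}
can hold for some equation \eqref{eq}. Faster decay is impossible
(Remark \ref{sharp}). The exact rate matters: it is the rate \eqref{main} that
gives, after rescaling to $h\Z^d$, an estimate independent of $h$.

We show that \eqref{main} is attained in every dimension $d\ge1$. For any $\ve>0$
we construct\\
a) a finite-range operator $\bH$ that satisfies \eqref{main} and
$\|\bH+\Delta\|_{l^2\to l^2}<\ve$;\\
b) a five-point weighted Laplacian on $\Z$,
\begin{equation}\label{L}
 L\psi(n)=\frac1{\mu_n}\sum_{1\le|m-n|\le2}b_{nm}\big(\psi(n)-\psi(m)\big),
 \qquad b_{nm}=b_{mn},
\end{equation}
with nearly constant weights,
\begin{equation}\label{weights}
 |\mu_n-1|<\ve,\qquad |b_{n,n+1}-1|<\ve,\qquad |b_{n,n+2}-2|<\ve ,
\end{equation}
such that \eqref{main} holds for $\bL=L_1+\dots+L_d$, where $L_j$ is $L$ acting in
the variable $x_j$.

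In both cases the spectrum is an interval and is purely absolutely continuous.
Both statements follow from Theorem \ref{general}, which treats a class of symbols
of arbitrary range. That theorem also gives a Klein--Gordon chain with decay
$|t|^{-1/2}$.

The operator $\bL$ defines a conservative difference scheme with a fixed stencil.
This scheme satisfies the Strichartz estimates of the Schr\"odinger equation in
$\R^d$ for all data, uniformly in the mesh size and without loss of derivatives.
It converges for the mass-critical nonlinear equation with $L^2$ data.

The idea of the construction is the following. Suppose that at the energy of an
inflection point there is a second wave, which moves in the same direction with a
different speed. We join the two corresponding sheets of the spectral curve by
thin handles. The handles lie over non-real energies, so they open no gaps, and
they do not change the range of the operator. We let them accumulate at the
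inflection energy along two rays. In the limit the curvature of the dispersion
relation changes sign by a jump and stays away from zero. A second wave is
essential, so the method does not apply to nearest-neighbour operators.

We now describe the earlier work. On $\Z$ the rate $|t|^{-1/3}$ was proved on the
continuous subspace for decaying potentials in \cite{PS}, \cite{EKT}, and for all
periodic Jacobi matrices by Damanik, Fillman and Young \cite{DFY}. Every exponent
below $1/3$ was obtained for small analytic quasi-periodic potentials in
\cite{BZ} and for a class of limit-periodic operators in \cite{BDFY}. Faster rates
were found for operators of infinite range. Kerner, Post, Sabri and T\"aufer
\cite{KPST} obtained $|t|^{-1/2}$ for the hopping $|m-n|^{-2}$. Their symbol avoids
inflection points by having a corner, and our dispersion relation uses a
singularity for the same purpose. Leclerc, Sabri and Sahlsten \cite{LSS} obtained
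arbitrarily fast polynomial decay for lacunary hopping, and showed that a locally
finite crystal cannot exceed $|t|^{-1/2}$. We know of no earlier finite-range
operator that satisfies \eqref{main}.

Ignat and Zuazua \cite{IZ}, \cite{IZ2} showed that the standard conservative scheme
does not satisfy the continuum estimates uniformly in the mesh size. They restored
the estimates by Fourier filtering, numerical viscosity or two-grid data. Hong and
Yang \cite{HY} proved uniform estimates for the standard scheme with a loss of
derivatives.

The passage from a compact Riemann surface to a band matrix in \S\ref{finite} is
the classical construction of Krichever \cite{Kr} and of van Moerbeke and Mumford
\cite{MM}; see \cite{SVY} for its self-adjoint form. Exponentially short complex
cuts are familiar from the theory of soliton gases \cite{ET}. Correcting a group
delay by a sum of Poisson kernels is the principle of all-pass filters. Our
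contribution is the choice of the cuts and the estimates uniform in the genus.

Section \ref{curve} introduces the surfaces and estimates their quasimomentum.
Section \ref{operator} constructs the operators and passes to infinite genus.
The estimate \eqref{main} is proved in \S\ref{decay}, and the Klein--Gordon chain
is treated in \S\ref{KG}. Appendices A and B contain two elementary lemmas, and
Appendix C contains the application to difference schemes.

\section{Spectral curve}\label{curve}

\subsection{Admissible symbols}

Let $\T=\R/2\pi\Z$, and let
\[
 p(k)=\sum_{|j|\le r}p_je^{ijk},\qquad p_j=p_{-j}\in\R,\quad p_r\ne0,\quad r\ge1,
\]
be the symbol of the matrix $(p_{m-n})$. Its spectrum is the interval
$\Sigma=p(\T)$. Let $f$ be real analytic near $\Sigma$ with $f'>0$, and put
$\Om=f\circ p$. For the Schr\"odinger equation $f(E)=E$ and $\Om=p$.

\begin{definition}\label{adm}
The function $\Om$ is admissible if the following two conditions hold.\\
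i) At every zero of $\Om''$ we have $\Om'\ne0$ and $\Om'''\ne0$. We denote these
zeros by $\pm v_1,\dots,\pm v_\ell\in\T$, where $\Om'(v_s)>0$.\\
ii) There are distinct points $\tv_1,\dots,\tv_\ell\in\T$ such that
\[
 \Om(\tv_s)=\Om(v_s),\qquad 0<\Om'(\tv_s)\ne\Om'(v_s),\qquad \Om''(\tv_s)\ne0 .
\]
\end{definition}

\begin{lemma}\label{examples}
The following symbols are admissible, with $f(E)=E$:\\
i) $p(k)=2(1-\cos k)+4(1-\cos2k)$;\\
ii) $p(k)=2(1-\cos k)+\ve(1-\cos Nk)$, for any $\ve>0$ and all sufficiently
large $N$.
\end{lemma}

The proof is given in Appendix A. In the rest of \S\ref{curve} and in
\S\ref{operator} we fix an admissible $\Om$. The set $Z=\{\pm v_s,\pm\tv_s\}$
consists of $4\ell$ distinct points, and $0\notin Z$. We split it into the
{\em pairs} $(v_s,\tv_s)$ and $(-v_s,-\tv_s)$.

\subsection{Handles}

Let $X_0$ be the Riemann sphere with the coordinate $\zeta=e^{ik}$. We regard $\T$
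as its unit circle and denote the point $\zeta=0$ by $o$. Near $v\in Z$ we use the
coordinate $z=\Om(k)-\Om(v)$, with inverse $k=k_v(z)$. Then $k_{-v}=-k_v$,
$k_v(\bar z)=\overline{k_v(z)}$ and $k''_{v_s}(0)=0$. By Definition \ref{adm},
\[
 A_s:=k'''_{v_s}(0)\ne0,\qquad q_s:=k'_{v_s}(0)-k'_{\tv_s}(0)\ne0,\qquad
 k''_{\tv_s}(0)\ne0 .
\]
Put $D_v(\sigma)=k_v(\{|z|<\sigma\})$ and $D(\sigma)=\bigcup_{v\in Z}D_v(\sigma)$.
We fix $\de>0$ so small that the $D_v(2\de)$ are disjoint coordinate discs in which
$p=f^{-1}(\Om(v)+z)$, and
\begin{equation}\label{delta}
 \frac{k''_{v_s}(x)}{A_sx}\ge\frac12,\qquad k''_{\tv_s}(x)\ne0,
 \qquad x\in\R,\quad 0<|x|\le\de .
\end{equation}
For each $s$ we choose the angle $\beta_s\in\{\pi/6,\pi/3\}$ so that
\begin{equation}\label{angle}
 A_s\,q_s\cos2\beta_s<0 .
\end{equation}
The effect of two symmetric handles on the curvature will be described by
\[
 \varphi_\beta(y)=\Im\big[(y-e^{i\beta})^{-2}+(y+e^{-i\beta})^{-2}\big],\qquad y\in\R .
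\]

\begin{lemma}\label{sum}
There are $\lambda\in(0,1)$ and $K>1$ with the following properties. For
$\beta\in\{\pi/6,\pi/3\}$ and $J\ge0$ the sums
$\Phi_{\beta,J}(y)=\sum_{j=0}^J\varphi_\beta(\lambda^{-j}y)$ are bounded uniformly
in $y$ and $J$, and
\[
 -\sgn(y\cos2\beta)\,\Phi_{\beta,J}(y)\ge1,\qquad K\lambda^J\le|y|\le1/K .
\]
\end{lemma}

The proof is given in Appendix B. The surface depends on a small number $w>0$ and
an integer $J\ge0$. In \S\S\ref{curve}--\ref{operator} all constants $C,c>0$, the
constants in $O(\cdot)$, and the required smallness of $w$ depend only on $p$, $f$
and the choices made so far. In particular, they do not depend on $J$.

The centres of the handles are the points of
\[
 \cA_s=\{w\lambda^je^{i\beta_s},\ -w\lambda^je^{-i\beta_s}:\ 0\le j\le J\}.
\]
They satisfy $\Im a\ge|a|/2$, and their moduli form a geometric progression. Fix
$c_0\in(0,1/8)$, depending only on $\lambda$, such that the discs
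$|z-a|\le4c_0|a|$, $a\in\cA_s$, are disjoint. For $a\in\cA_s$ we define $R_a$ and
the variable $\xi$ by
\begin{equation}\label{jouk}
 \log R_a=\frac1{w^2|a|},\qquad z=a+\frac{c_0|a|}{R_a}\Big(\xi+\frac1\xi\Big).
\end{equation}
The circle $|\xi|=1$ is mapped onto a short horizontal segment $I_a$. The circle
$|\xi|=R_a$ is mapped onto an ellipse $\mathcal E_a$, on which
$c_0|a|/2\le|z-a|\le2c_0|a|$.

For each pair $(v,\tv)=\pm(v_s,\tv_s)$ we cut the two discs $D_v(2\de)$ and
$D_{\tv}(2\de)$ along all the segments $z\in I_a$ and $z\in\overline{I_a}$,
$a\in\cA_s$, where the bar denotes complex conjugation. We then glue the two discs
crosswise along the cuts. They become a double cover of $\{|z|<2\de\}$, branched at
the ends of the segments. Let $X$ be the resulting compact Riemann surface. Off the
cuts we identify $X$ with $X_0$. All the cuts lie in $D(2w)$.

The maps $\tau k=\bar k$ and $\kappa k=-\bar k$ extend to antiholomorphic
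involutions of $X$. Since $\Om'(v)$ and $\Om'(\tv)$ have the same sign, we have
glued only points with the same sign of $\Im k$. Hence $\T$ divides $X$ into two
parts, $X_+\ni o$ and $X_-=\tau X_+$, and $\kappa$ preserves each of them. The
function $p$ takes equal values at glued points. It is therefore meromorphic on
$X$, with poles of order $r$ at $o$ and $\tau o$ and no others.

\subsection{Quasimomentum near inflection points}

Let $G$ be the Green function of $X_+$ with pole at $o$. It is harmonic in
$X_+\setminus\{o\}$ and vanishes on $\T$, and $G-\Im k$ is bounded near $o$. We
extend it to $X$ by $G\circ\tau=-G$. By uniqueness, $G\circ\kappa=G$.

The differential $d\theta=2i\,\partial G$ is meromorphic on $X$. Its only poles are
simple poles at $o$ and $\tau o$, where $d\theta/dk=1$. Its integral $\theta$,
normalized by $\theta=0$ at $k=0$, is the {\em quasimomentum}. It has real periods,
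and $\Im\theta=G$. Along the real axis $\theta(k)$ is real and odd, and
$\theta(k+2\pi)=\theta(k)+2\pi$ by the residue theorem.

\begin{prop}\label{phase}
For sufficiently small $w$ and all $J$,
\begin{equation}\label{bilip}
 \frac12\le\frac{d\theta}{dk}\le2,\qquad
 \Big|\frac{d^2\theta}{dk^2}\Big|\le C,\qquad k\in\T,
\end{equation}
and
\begin{equation}\label{curv}
 \Big|\frac{d^2\Om}{d\theta^2}\Big|\ge cw^2,\qquad k\in\T\setminus D(Kw\lambda^J).
\end{equation}
\end{prop}

\begin{proof}
We write $G_v(z)=G(k_v(z))$ and $W=G-\Im k$.

{\bf Step i)}. We begin with a rough bound. Let $M=\max_{\partial D(\de)}|G|$. On
the double cover of a half-disc $\{|z|<\de,\ \pm\Im z>0\}$ the function $G$ is
harmonic, and it vanishes over the diameter. Comparison with the harmonic measure
of the semicircle gives $|G_v(z)|\le CM|\Im z|$ for $|z|\le\de/2$. The function $W$
is harmonic on $X_0\setminus D(2w)$, including $o$ and $\tau o$. By the maximum
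principle, $|W|\le C(M+1)w$ there. Hence $M\le C+C(M+1)w$, so that $M\le C$ for
small $w$. Thus
\begin{equation}\label{rough}
 |G_v(z)|\le C|\Im z|\quad\text{for }|z|\le\de/2,\qquad
 |W|\le Cw\quad\text{on }X_0\setminus D(2w).
\end{equation}

{\bf Step ii)}. Next we separate the contribution of each handle. Because of the
symmetry $\kappa$, it suffices to consider a pair $(v,\tv)=(v_s,\tv_s)$. We omit
the index $s$. The sum $G_v+G_{\tv}$ extends harmonically across the cuts. Put
$u=G_v-G_{\tv}$.

For $a\in\cA$, the part of the double cover that lies over $\mathcal E_a$ and its
interior is the annulus $R_a^{-1}\le|\xi|\le R_a$. The sheet $v$ is $|\xi|>1$, and
$\xi\mapsto1/\xi$ exchanges the sheets. So $u$ extends to a harmonic function on
the annulus, which is odd under $\xi\mapsto1/\xi$. By \eqref{rough} it is bounded
by $C|a|$. Therefore
\begin{equation}\label{laurent}
 u=\om_a\log|\xi|+\Re\sum_{l\ge1}\nu_l(\xi^l-\xi^{-l}),\qquad
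 |\nu_l|\le C|a|R_a^{-l},
\end{equation}
where the bound comes from the Fourier coefficients on $|\xi|=R_a$. Taking the
mean over this circle, we obtain
\begin{equation}\label{mean}
 \om_a=\frac{w^2|a|}{2\pi}\int_0^{2\pi}u\big|_{\xi=R_ae^{i\phi}}\,d\phi,
 \qquad |\om_a|\le Cw^2|a|^2 .
\end{equation}
Consider the function
\[
 F_a(z)=-\om_a\log(1+\xi^{-2})-2\sum_{l\ge1}\nu_l\xi^{-l},\qquad|\xi|>1,
\]
which is holomorphic in $\C\setminus I_a$. If $|z-a|\ge c_0|a|/2$, then
$|\xi|\ge R_a/4$. Since $R_a^{-1}\le w^2|a|$, this gives
\begin{equation}\label{Fa}
 |F_a(z)|\le C|a|R_a^{-2}\le Cw^4|a|^3,\qquad |z-a|\ge c_0|a|/2 .
\end{equation}
By \eqref{jouk} and \eqref{laurent},
\[
 u-\om_a\log|z-a|-\Re F_a=\mathrm{const}+\Re\sum_{l\ge1}\nu_l(\xi^l+\xi^{-l}),
\]
and the right side is harmonic in $z$ across $I_a$. Put
\[
 U_a(z)=\om_a\log\Big|\frac{z-a}{z-\bar a}\Big|+\Re F_a(z)-\Re F_a(\bar z),
 \qquad U=\sum_{a\in\cA}U_a .
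\]
Since $u(\bar z)=-u(z)$, the difference $u-U$ is harmonic across all the cuts. Hence
\begin{equation}\label{split}
 G_v=\Im k_v+\tfrac12U+g_v,\qquad G_{\tv}=\Im k_{\tv}-\tfrac12U+g_{\tv},
\end{equation}
where $g_v$ and $g_{\tv}$ are harmonic in $|z|<2\de$ and vanish on the real axis.
From \eqref{mean} and \eqref{Fa} we also get
\begin{equation}\label{Ua}
 |U_a(z)|\le Cw^2|a|^2,\qquad\text{if }\ |z-a|,\ |z-\bar a|\ge c_0|a|/2 .
\end{equation}

{\bf Step iii)}. Now we show that the regular parts are small. Let $M_1$ be the
maximum of all the functions $|g_{v_s}|$, $|g_{\tv_s}|$ in $|z|\le\de$. They vanish
at $z=0$, so there is a fixed $\sigma\in(0,\de/8)$ such that they are bounded by
$M_1/2$ in $|z|\le\sigma$. For $|z|\ge\sigma$ and small $w$,
\[
 |U(z)|\le C\sum_a\big(|\om_a||a|+w^4|a|^3\big)\le Cw^5 .
\]
By \eqref{split} and the maximum principle, $|W|\le M_1/2+Cw^5$ on
$X_0\setminus D(\sigma)$. Using \eqref{split} again on $|z|=\de$, we find
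$M_1\le M_1/2+Cw^5$. Therefore
\begin{equation}\label{regular}
 |g_v|+|g_{\tv}|\le Cw^5\quad\text{for }|z|\le\de,\qquad
 |W|\le Cw^5\quad\text{on }X_0\setminus D(\de/8).
\end{equation}

{\bf Step iv)}. We compute $\om_a$. Write $z=x+iy$. For $a'\in\cA$ the function
$U_{a'}$ is harmonic in $|z|\le|a'|/2$, satisfies \eqref{Ua} there, and vanishes
on the real axis. Hence $|\partial_yU_{a'}(0)|\le Cw^2|a'|$, and
\[
 q^*:=\partial_yu(0)=q+O(w^3).
\]
Let $z\in\mathcal E_a$, so that $|z|\le5|a|/4$. If $|a'|\ge4|a|$, Taylor's formula
gives
\[
 |U_{a'}(z)-y\,\partial_yU_{a'}(0)|\le Cw^2|a|^2 .
\]
There are at most $C\log(1/|a|)$ such points $a'$. If $|a'|<4|a|$, the same
difference is at most $Cw^2|a'||a|$ by \eqref{Ua}, and these terms add up to
$O(|a|^2)$. Finally, $u-U$ is a uniformly bounded harmonic function in $|z|\le\de$
which vanishes on the real axis, so Taylor's formula applies to it too. Altogether
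$u(z)=q^*y+O(|a|^{3/2})$ on $\mathcal E_a$. The mean of $z$ over $|\xi|=R_a$ equals
$a$. So \eqref{mean} gives
\begin{equation}\label{flux}
 \om_a=w^2|a|^2\big(q^*\sin\beta+O(|a|^{1/2})\big).
\end{equation}

{\bf Step v)}. For real $|x|\le\de/4$ put $\theta_v(x)=\theta(k_v(x))$. The
Cauchy--Riemann equations give $\theta_v'(x)=\partial_yG_v(x)$. By \eqref{split},
\begin{equation}\label{first}
 \theta_v'(x)=k_v'(x)-\sum_a\om_a\Im\frac1{x-a}+O(w^5).
\end{equation}
The derivative of the remainder is also $O(w^5)$. This follows from \eqref{regular}
and from Cauchy's estimate for $F_a$ in the disc $|z-x|\le|a|/4$, where \eqref{Fa}
holds. The sum in \eqref{first} is $O(w^3)$, because $|x-a|\ge|a|/2$. We
differentiate \eqref{first}, insert \eqref{flux}, and use
$\sum_a|a|^{1/2}\le Cw^{1/2}$ and the boundedness of $\Phi_{\beta,J}$. The result is
\begin{equation}\label{second}
 \theta_v''(x)=k_v''(x)+w^2q\sin\beta\;\Phi_{\beta,J}(x/w)+O(w^{5/2}).
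\end{equation}
For $\tv$ the same formulas hold with the opposite sign of the sums. This proves
\eqref{bilip} on $\T\cap D(\de/4)$.

If $Kw\lambda^J\le|x|\le w/K$, the first two terms in \eqref{second} both have the
sign of $Ax$, by \eqref{delta}, \eqref{angle} and Lemma \ref{sum}. Hence
$|\theta_v''|\ge w^2|q|/2-Cw^{5/2}$. If $w/K\le|x|\le\de/4$, then
$|\theta_v''|\ge cw-Cw^2$. On the second sheet $|\theta_{\tv}''|\ge c-Cw^2$. Since
$\Om=\Om(v)+x$, we have $d^2\Om/d\theta^2=-\theta_v''/(\theta_v')^3$, and similarly
for $\tv$. This proves \eqref{curv} in $D(\de/4)$.

On $\T\setminus D(\de/4)$ we have $|\Om''|\ge c$. There \eqref{regular} gives
$d\theta/dk=1+O(w^5)$ and $d^2\theta/dk^2=O(w^5)$, and both claims follow.
\end{proof}

\section{Perturbed operator}\label{operator}

\subsection{Finite genus}\label{finite}

Let $\mathsf g$ be the genus of $X$. The differential $d\theta$ has $2\mathsf g$
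zeros. They are symmetric under $\tau$ and $\kappa$, and by \eqref{bilip} none of
them lies on $\T$. Let $\cD$ be the divisor of the zeros in $X_-$. Then
$\deg\cD=\mathsf g$, $\kappa\cD=\cD$, and
\begin{equation}\label{div}
 (d\theta)=\cD+\tau\cD-o-\tau o .
\end{equation}
For a meromorphic function $F$ on $X$ put $F^*=\overline{F\circ\tau}$. This function
is meromorphic and equals $\bar F$ on $\T$. We use the scalar product
$\langle F_1,F_2\rangle=\frac1{2\pi}\int_\T F_1\bar F_2\,d\theta$ and the spaces
\[
 \cL(m,n)=\{F:\ (F)\ge-\cD+m\,o-n\,\tau o\},\qquad m,n\in\Z .
\]
On the sphere $X_0$ such a space would be spanned by $\zeta^m,\dots,\zeta^n$.

\begin{lemma}\label{model}
For each $n$ there is a unique $e_n\in\cL(n,n)$ of norm one such that
$e_n\sim\gamma_n\zeta^n$ at $o$ with $\gamma_n>0$. The matrix
$H_J(m,n)=\langle pe_n,e_m\rangle$ is real and symmetric, has range $r$, and
\begin{equation}\label{rec}
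 \sum_mH_J(n,m)e_m=p\,e_n .
\end{equation}
Its spectrum lies in $\Sigma$, and for every continuous function $\chi$ on $\Sigma$
\begin{equation}\label{calc}
 \chi(H_J)(m,n)=\frac1{2\pi}\int_\T\chi(p)\,e_n\bar e_m\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_1\in\cL(m_1,n_1)$, $F_2\in\cL(m_2,n_2)$ and $m_1>n_2$. By \eqref{div} the
differential $F_1F_2^*\,d\theta$ is holomorphic in the closure of $X_+$. Hence
$\langle F_1,F_2\rangle=0$. In particular, $\cL(m,m-1)=\{0\}$. Increasing $n$ by one
increases $\dim\cL(m,n)$ by at most one. On the other hand, the Riemann--Roch
theorem gives $\dim\cL(m,n)\ge(\mathsf g+n-m)-\mathsf g+1$. So
$\dim\cL(m,n)=n-m+1$ for $n\ge m$.

A nonzero element of $\cL(n,n)$ has order exactly $n$ at $o$, because
$\cL(n+1,n)=\{0\}$. This defines $e_n$. These functions are orthonormal, and
$e_m,\dots,e_n$ form a basis of $\cL(m,n)$. Uniqueness gives
$\overline{e_n\circ\kappa}=e_n$, that is, $e_n(-k)=\overline{e_n(k)}$ on $\T$. Since
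$p$ and $d\theta/dk$ are even, $H_J$ is real and symmetric. The inclusion
$pe_n\in\cL(n-r,n+r)$ gives the range of $H_J$ and \eqref{rec}. Thus the isometry
$\de_n\mapsto e_n$ carries $H_J$ to the multiplication by $p$ on an invariant
subspace, and the remaining claims follow.
\end{proof}

\subsection{Bounds for amplitudes}

We define the amplitudes by
\begin{equation}\label{alpha}
 \al_{mn}=e_ne_m^*\,e^{-i(n-m)\theta}\,\frac{d\theta}{dk},\qquad m,n\in\Z .
\end{equation}
They are $2\pi$-periodic functions of real $k$, and
\begin{equation}\label{real}
 \al_{nn}\ge0,\qquad\int_\T\al_{nn}\,dk=2\pi,\qquad
 |\al_{mn}|=\sqrt{\al_{mm}\al_{nn}}\quad\text{on }\T .
\end{equation}
Regarding $Z$ as a periodic subset of $\R$, put
\[
 \Pi=\{k\in\C:\ |\Im k|<c_1\dist(\Re k,Z)\}.
\]
We fix $c_1>0$ so small that $|\Im z|<|z|/3$ in $\Pi\cap D(\de/4)$. The discs
$|z-a|<c_0|a|$ lie in the sector $\Im z>|z|/3$. So $\Pi$ meets neither these discs
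nor their conjugates. The components of $\Pi$ are convex, and $\theta$ and
$\al_{mn}$ continue analytically from the real axis to each of them.

\begin{prop}\label{ampl}
For sufficiently small $w$ and all $J,m,n$ we have $|\al_{mn}|\le C$ on $\T$, in
$\Pi$, and on $X_0\setminus D(2w)$.
\end{prop}

\begin{proof}
Under continuation along a loop in $X$, the differential $\eta=\al_{mn}\,dk$ is
multiplied by a constant of modulus one. By \eqref{div} it is holomorphic except
for at most simple poles at $o$ and $\tau o$. So $|\al_{mn}|$ is single-valued and
subharmonic on $X_0$ outside the cuts, including $o$ and $\tau o$. Put
\[
 M_{mn}=\max_{X_0\setminus D(2w)}|\al_{mn}|=\max_{\partial D(2w)}|\al_{mn}|,
 \qquad M'_{mn}=\sup_{\T\cap D(\de/2)}|\al_{mn}| .
\]

{\bf Step i)}. Fix a pair $(v,\tv)$, and consider the Blaschke product
\[
 B(z)=\prod_{z_*}\frac{z-z_*}{z-\bar z_*},
\]
where $z_*$ runs over the ends of its segments $I_a$. At a branch point $dz$ has a
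simple zero, and $(z-z_*)^{1/2}$ is a local coordinate. Hence $|B|^{1/2}|\eta/dz|$
is subharmonic on the double cover of the half-disc $\{|z|<\de/2,\ \Im z>0\}$. It
is at most $CM'_{mn}$ over the diameter and at most $CM_{mn}$ over the semicircle.
So it is at most $C(M'_{mn}+|z|M_{mn})$ for $|z|\le\de/4$.

Suppose that $\Im z\ge0$ and $|z-a|\ge c_0|a|$ for all $a$. Then
$|z-z_*|\ge c(|z|+|z_*|)$, and
\[
 \log\frac1{|B(z)|^2}=\sum_{z_*}\log\Big(1+\frac{4\Im z\Im z_*}{|z-z_*|^2}\Big)
 \le C\sum_a\frac{|z||a|}{(|z|+|a|)^2}\le C .
\]
The last bound holds because the moduli $|a|$ form a geometric progression. The
lower half-disc is treated in the same way, with $1/B$ in place of $B$. Thus, on
both sheets,
\begin{equation}\label{two}
 |\al_{mn}|\le C\big(M'_{mn}+|z|M_{mn}\big)
\end{equation}
whenever $|z|\le\de/4$ and $|z-a|,|z-\bar a|\ge c_0|a|$ for all $a$. We apply this
for $|z|=2w$ and for all pairs. For small $w$ we obtain
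\begin{equation}\label{MM}
 M_{mn}\le CM'_{mn}.
\end{equation}

{\bf Step ii)}. Let $m=n$. Then $\eta$ is single-valued. The sum over the two sheets,
\[
 Q(z)=\al_{nn}(k_v(z))\,k_v'(z)+\al_{nn}(k_{\tv}(z))\,k_{\tv}'(z),
\]
has no jumps on the cuts and is $O(|z-z_*|^{-1/2})$ at each end $z_*$ of a cut. So
$Q$ is holomorphic in $|z|<2\de$. The maximum principle and Cauchy's estimate give
$|Q'|\le CM_{nn}$ for $|z|\le3\de/4$. On the real axis the two terms of $Q$ have the
same sign, and $\int_{-\de}^{\de}|Q|\,dx\le2\pi$ by \eqref{real}. Averaging over an
interval of length $h\le\de/4$, we get $|Q(x)|\le2\pi/h+ChM_{nn}$ for $|x|\le\de/2$.
Together with \eqref{MM} this gives
\[
 M'_{nn}\le C/h+ChM'_{nn}.
\]
A small fixed $h$ yields $M'_{nn}\le C$. By \eqref{real} and \eqref{MM} we conclude
that $M'_{mn}+M_{mn}\le C$ for all $m,n$. The bound in $\Pi$ now follows from
\eqref{two}.
\end{proof}

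\begin{cor}\label{close}
Uniformly in $J,m,n$,
\begin{equation}\label{near}
 H_J(m,n)=p_{m-n}+O(\sqrt w),\qquad
 |\al_{nn}(k)-1|\le\frac{Cw}{\dist(k,Z)},\quad k\in\T\setminus Z .
\end{equation}
Moreover, at $k=0$ we have
\begin{equation}\label{rho}
 \al_{mn}(0)=\rho_m\rho_n,\qquad\text{where }\ 0<\rho_n=1+O(\sqrt w).
\end{equation}
\end{cor}

\begin{proof}
For $|m-n|\le r$ put $\tilde\al_{mn}=e_ne_m^*\,\zeta^{m-n}\,d\theta/dk$. This function
is single-valued and holomorphic on $X_0\setminus D(2w)$. Its modulus is
$|\al_{mn}|e^{-(n-m)W}$. So it is bounded by $C$ there and on $\T$, by
Proposition \ref{ampl} and \eqref{rough}. The curves $\partial D(2w)$ have length
$O(w)$, and Cauchy's formula gives
\begin{equation}\label{cauchy}
 |\tilde\al_{mn}(k)-\tilde\al_{mn}(o)|\le C\min\{1,\ w/\dist(k,Z)\},\qquad k\in\T .
\end{equation}
The right side is $O(\sqrt w)$ in $L^1(\T)$.

The residue theorem on $X_+$ gives $\tilde\al_{nn}(o)=\langle e_n,e_n\rangle=1$.
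This proves the second part of \eqref{near}. It also shows that
$e_m^*\sim\gamma_m^{-1}\zeta^{-m}$ at $o$, so that
$\tilde\al_{mn}(o)=\gamma_n/\gamma_m>0$. By \eqref{real} and \eqref{cauchy},
$|\tilde\al_{mn}|=1+O(\sqrt w)$ in $L^1(\T)$. Hence $\tilde\al_{mn}(o)=1+O(\sqrt w)$,
and
\[
 H_J(m,n)=\frac1{2\pi}\int_\T p(k)\,e^{i(n-m)k}\,\tilde\al_{mn}(k)\,dk
 =p_{m-n}+O(\sqrt w).
\]
Finally, the values $e_n(0)$ at $k=0$ are real, and by \eqref{cauchy} we have
$e_n(0)e_m(0)\theta'(0)=1+O(\sqrt w)$ for $|m-n|\le1$. So all $e_n(0)$ have the same
sign, and \eqref{rho} holds with $\rho_n=|e_n(0)|\sqrt{\theta'(0)}$.
\end{proof}

\subsection{Limit of infinite genus}

We now fix a sufficiently small $w$ and let $J\to\infty$.

\begin{prop}\label{limit}
There are a real symmetric operator $H$ of range $r$ with spectrum in $\Sigma$, and
functions $\theta$, $\al_{mn}$ holomorphic in $\Pi$, with the following properties.\\
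i) For every continuous function $\chi$ on $\Sigma$,
\begin{equation}\label{repr}
 \chi(H)(m,n)=\frac1{2\pi}\int_\T\chi(p(k))\,e^{i(n-m)\theta(k)}\al_{mn}(k)\,dk .
\end{equation}
ii) The function $\theta$ is real on the real axis and $\theta(0)=0$. The bounds
\eqref{bilip} and \eqref{curv} hold on all of $\T\setminus Z$.\\
iii) We have $|\al_{mn}|\le C$ in $\Pi$, and \eqref{near}, \eqref{rho} hold with
$H$ in place of $H_J$.\\
iv) For $k\in\T\setminus Z$ the sequence $\psi(n)=e^{in\theta(k)}\al_{0n}(k)$
satisfies $H\psi=p(k)\psi$.
\end{prop}

\begin{proof}
The domain $\Pi$ does not depend on $J$. The amplitudes are uniformly bounded in
$\Pi$. So are the functions $\Im\theta=G$, by \eqref{rough}, and
$|\theta(k)|\le2|k|$ for real $k$. By Montel's theorem and a diagonal argument there
is a sequence $J\to\infty$ along which $\theta$ and all $\al_{mn}$ converge locally
uniformly in $\Pi$, and all entries $H_J(m,n)$ converge.

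The operators $H_J$ have range $r$ and spectra in the interval $\Sigma$. So they
converge strongly to an operator $H$ with the same properties, and
$\chi(H_J)\to\chi(H)$ strongly. Now \eqref{repr} follows from \eqref{calc} and
\eqref{alpha} by dominated convergence. The bounds in ii) and iii) pass to the
limit, and the exceptional set in \eqref{curv} shrinks to $Z$. To obtain iv), we
multiply \eqref{rec} by $\bar e_0\,d\theta/dk$ and pass to the limit.
\end{proof}

\section{Long-time decay}\label{decay}

The derivatives of the amplitudes may grow as $1/\dist(k,Z)$. The following form of
van der Corput's lemma shows that this causes no loss.

\begin{lemma}\label{vdc}
Let $\Psi\in C^2(0,b)$ be real with $|\Psi''|\ge\Lambda>0$, and let $g\in C^1(0,b)$
satisfy $|g(y)|+y|g'(y)|\le1$. Then, with an absolute constant $C$,
\[
 \Big|\int_0^be^{i\Psi(y)}g(y)\,dy\Big|\le C\Lambda^{-1/2}.
\]
\end{lemma}

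\begin{proof}
The derivative $\Psi'$ is monotone, and there is $y_0\in[0,b]$ such that
$|\Psi'(y)|\ge\Lambda|y-y_0|$. Put $h=\Lambda^{-1/2}$. The set where $y<h$ or
$|y-y_0|<h$ contributes at most $3h$. Its complement $I$ consists of at most two
intervals, on which we integrate by parts. The boundary terms and the term
containing $(1/\Psi')'$ are $O(1/(\Lambda h))$, since $1/\Psi'$ is monotone on each
interval. The remaining term is bounded by
\[
 \int_I\frac{|g'|}{|\Psi'|}\,dy\le
 \frac1{2\Lambda}\int_I\Big(\frac1{y^2}+\frac1{(y-y_0)^2}\Big)dy
 \le\frac3{2\Lambda h}.\qedhere
\]
\end{proof}

\begin{theorem}\label{general}
Let $\Om=f\circ p$ be admissible, and let $\ve>0$. Then there is a real symmetric
operator $H$ on $l^2(\Z)$ of range $r$, with $\sup_{m,n}|H(m,n)-p_{m-n}|<\ve$, such
that for every $\chi\in C^1(\Sigma)$
\begin{equation}\label{disp}
 \|\chi(H)e^{-itf(H)}\|_{1,\infty}\le C(\chi,H)\,|t|^{-1/2},\qquad t\ne0 .
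\end{equation}
The spectrum of $H$ equals $\Sigma$ and is purely absolutely continuous.
\end{theorem}

\begin{proof}
We take $H$ from Proposition \ref{limit}, with $w$ so small that the error in
\eqref{near} is less than $\ve$. By \eqref{repr}, the entry $(m,n)$ of the operator
in \eqref{disp} equals
\[
 \frac1{2\pi}\int_\T e^{i((n-m)\theta-t\Om)}\,\chi(p)\,\al_{mn}\,dk .
\]
We cut each of the $4\ell$ arcs of $\T\setminus Z$ in half. On a half-arc with
endpoint $v\in Z$ we use the variable $y=|\theta(k)-\theta(v)|$, where $\theta(v)$
is the one-sided limit. By \eqref{bilip}, $y$ is comparable to $\dist(k,Z)$.
Cauchy's estimate in $\Pi$ gives $|\al_{mn}'(k)|\le C/\dist(k,Z)$. Together with
\eqref{bilip} this shows that $g=\chi(p)\,\al_{mn}\,dk/d\theta$ satisfies
$|g|+y|dg/dy|\le C$ uniformly in $m,n$. The term $(n-m)\theta$ is linear in $y$. So
by Proposition \ref{limit} ii) the second derivative of the phase has modulus at
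least $cw^2|t|$. Lemma \ref{vdc} gives \eqref{disp}.

The spectral measure of $\de_n$ is the image of $\al_{nn}\,dk/2\pi$ under $p$. It is
absolutely continuous, since $p'$ has finitely many zeros. On each arc of
$\T\setminus Z$ the function $\al_{nn}$ is analytic, and by \eqref{near} it does not
vanish at the midpoint. So $\al_{nn}>0$ almost everywhere, and the support of the
measure is $\Sigma$.
\end{proof}

\begin{theorem}\label{lattice}
Let $d\ge1$ and $\ve>0$.\\
a) There is a real symmetric finite-range operator $\bH$ on $l^2(\Z^d)$ with
$\|\bH+\Delta\|_{l^2\to l^2}<\ve$ that satisfies \eqref{main}.\\
b) There is an operator \eqref{L} with weights \eqref{weights} such that
$\bL=L_1+\dots+L_d$ satisfies \eqref{main}.\\
In both cases the spectrum is an interval and is purely absolutely continuous.
\end{theorem}

\begin{proof}
Let $H$ be given by Theorem \ref{general} with $f(E)=E$, and let $\bH$ be the sum of
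$d$ copies of $H$ acting in the variables $x_1,\dots,x_d$. Then
\[
 e^{-it\bH}(x,y)=\prod_{j=1}^de^{-itH}(x_j,y_j),
\]
which gives \eqref{main}. The spectral measure of each $\de_x$ is a convolution of
$d$ absolutely continuous measures with support $\Sigma$. This gives the claim on
the spectrum.

a) We use the symbol of Lemma \ref{examples} ii), with $\ve/(4d)$ in place of $\ve$.
Once $N$ is fixed, we choose $H$ with $\sup|H(m,n)-p_{m-n}|<\ve/(2d(2N+1))$. Then
$\|\bH+\Delta\|<\ve/2+\ve/2$.

b) We use the symbol of Lemma \ref{examples} i). It has $p_1=-1$, $p_2=-2$ and
$p(0)=0$. By Proposition \ref{limit} iv) and \eqref{rho}, $H\rho=0$. Therefore
$L=\rho^{-1}H\rho$ has the form \eqref{L}, with
\[
 \mu_n=\rho_n^2,\qquad b_{nm}=-\rho_n\rho_mH(n,m).
\]
For small $w$ these weights satisfy \eqref{weights}. The operator $\bL$ is conjugate
to $\bH$ by the multiplier $\prod_j\rho_{x_j}$, which is bounded above and below.
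So $\bL$ satisfies \eqref{main}. In $l^2$ with the weight $\prod_j\mu_{x_j}$ it is
self-adjoint and unitarily equivalent to $\bH$.
\end{proof}

\begin{remark}\label{sharp}
Every bounded self-adjoint operator $\bH$ of finite range on $l^2(\Z^d)$ satisfies
$\|e^{-it\bH}\|_{1,\infty}\ge c(1+|t|)^{-d/2}$. So the rate in
Theorem \ref{lattice} is exact.
\end{remark}

\begin{proof}
The commutators $[x_j,\bH]$ are bounded, and hence
$\|x_je^{-it\bH}\de_0\|_{l^2}\le C|t|$. By Chebyshev's inequality, at least half of
the mass of $e^{-it\bH}\de_0$ lies in a cube of side $C(1+|t|)$.
\end{proof}

\section{Klein--Gordon chain}\label{KG}

The operator \eqref{L} also describes masses $\mu_n$ joined by springs $b_{nm}$. We
consider the pinned chain
\begin{equation}\label{KGE}
 \ddot\psi=-(L+m_0^2)\psi,\qquad \psi(0)=\psi_0,\quad\dot\psi(0)=\psi_1 .
\end{equation}

\begin{theorem}
For every sufficiently large $m_0$ and every $\ve>0$ there are weights
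\eqref{weights} such that the solutions of \eqref{KGE} satisfy
\[
 \|\psi(t)\|_{l^\infty}+\|\dot\psi(t)\|_{l^\infty}
 \le C|t|^{-1/2}\big(\|\psi_0\|_{l^1}+\|\psi_1\|_{l^1}\big).
\]
\end{theorem}

\begin{proof}
Take $p$ from Lemma \ref{examples} i) and $f(E)=\sqrt{m_0^2+E}$. Then
$2m_0(\Om-m_0)\to p$ in $C^3(\T)$ as $m_0\to\infty$. The conditions of
Definition \ref{adm} are invariant under increasing affine changes of $\Om$. By the
implicit function theorem they persist under even perturbations that are small in
$C^3$. So $\Om$ is admissible for large $m_0$. We define $L=\rho^{-1}H\rho$ as in the
proof of Theorem \ref{lattice}. Then
\[
 \rho\,\psi(t)=\cos(tf(H))\,\rho\psi_0+f(H)^{-1}\sin(tf(H))\,\rho\psi_1 ,
\]
and it remains to apply \eqref{disp} with $\chi=1$, $f$ and $1/f$.
\end{proof}

\section{Appendix A}

This appendix contains the proof of Lemma \ref{examples}.

i) With $y=\cos k$ we have
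\[
 p=10-2y-8y^2,\qquad p'(k)=(2+16y)\sin k,\qquad p''(k)=2(16y^2+y-8).
\]
The last polynomial has the simple roots $y_{1,2}=(-1\pm\sqrt{513})/32$, that is,
$y_1=0.676\ldots$ and $y_2=-0.739\ldots$ At the corresponding points $p'\ne0$ and
$p'''\ne0$. The same values of $p$ are taken at $\tilde y_s=-1/4-y_s$, that is, at
$\tilde y_1=-0.926\ldots$ and $\tilde y_2=0.489\ldots$ These two numbers lie in
$(-1,1)$ and differ from $y_1,y_2$. We choose $\tv_s$ with $\cos\tv_s=\tilde y_s$
and $p'(\tv_s)>0$. Since $|2+16\tilde y_s|=|2+16y_s|$ and $|\tilde y_s|\ne|y_s|$, we
have $p'(\tv_s)\ne p'(v_s)$.

ii) Fix $\ve$ and let $N$ be large. At a zero of $p''$ we have
$\ve\cos Nk=-2N^{-2}\cos k$. So $|\sin Nk|$ is close to $1$, and therefore $p'\ne0$
and $p'''\ne0$. At such a point
\[
 p(k)=2+\ve-2(1-N^{-2})\cos k .
\]
This value determines $k$ up to sign. So the values $p(v_s)$ are distinct, and
$p''(k)\ne0$ at every $k\ne v_s$ with $p(k)=p(v_s)$ and $p'(k)>0$. It remains to find
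such a point with $p'(k)\ne p'(v_s)$.

Put $E=p(v_s)$ and $V=p'(v_s)$. We have $Nv_s=\pi/2+O(N^{-2})$ modulo $2\pi$. On each
of the intervals $|k-v_s-2\pi j/N|\le\pi/(4N)$, $j=1,\dots,4$, the derivative $p'$ is
positive, and $p-E=\mp\ve/\sqrt2+O(1/N)$ at the two ends. Counting $v_s$, we obtain
five points with $p=E$ and $p'>0$. Any point with $p=E$ and $p'=V$ is a zero of
\[
 N^2(2+\ve-E-2\cos k)^2+(V-2\sin k)^2-\ve^2N^2 .
\]
This trigonometric polynomial has degree exactly two, so it has at most four zeros
on $\T$. Hence one of the five points has $p'\ne V$.

\section{Appendix B}

This appendix contains the proof of Lemma \ref{sum}. The function $\varphi_\beta$ is
smooth and odd, and
\begin{equation}\label{phib}
 |\varphi_\beta(y)|+|y\varphi_\beta'(y)|\le C\min\{|y|,\,y^{-2}\}.
\end{equation}
We have $\varphi_\beta=\Im F$, where $F(y)=(y-e^{i\beta})^{-2}+(y+e^{-i\beta})^{-2}$
is holomorphic in the closed lower half-plane and $F(0)=2\cos2\beta$. Therefore
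\[
 \int_0^\infty\varphi_\beta(y)\frac{dy}y
 =\frac12\Im\ \mathrm{p.v.}\!\int_\R F(y)\frac{dy}y
 =\frac12\Im\big(-i\pi F(0)\big)=-\pi\cos2\beta .
\]
For $\beta=\pi/6$ and $\beta=\pi/3$ this number has modulus $\pi/2$. We compare the
integral with its Riemann sum in the variable $\log y$. For all $y>0$,
\[
 \Big|\sum_{j\in\Z}\varphi_\beta(\lambda^{-j}y)
 +\frac{\pi\cos2\beta}{\log(1/\lambda)}\Big|
 \le\int_0^\infty|\varphi_\beta'(y')|\,dy'<\infty .
\]
We fix $\lambda$ so close to $1$ that the full sum has the sign of $-\cos2\beta$ and
modulus at least $2$. By \eqref{phib}, the terms with $j<0$ or $j>J$ contribute at
most $C_\lambda(y+\lambda^{2J}y^{-2})$. If $K$ is large, this is at most $1$ for
$K\lambda^J\le y\le1/K$. The case $y<0$ follows since $\varphi_\beta$ is odd. The
uniform bound for $\Phi_{\beta,J}$ also follows from \eqref{phib}.

\section{Appendix C. Continuum limit}

Let $\bL$ be the operator constructed in Theorem \ref{lattice} b), and put
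\[
 c_*=9/\theta'(0)^2,\qquad \bL_h=(c_*h^2)^{-1}\bL,\qquad h>0 .
\]
We identify sequences on $\Z^d$ with functions on $\R^d$ that are constant on the
cubes $h(x+[0,1)^d)$, $x\in\Z^d$. Let $P_h$ be the averaging over these cubes. Put
$S_h(t)=e^{-it\bL_h}P_h$ and $S(t)=e^{it\Delta_{\R^d}}$.

A pair $(q,s)$ is called a Strichartz pair if $q,s\ge2$, $2/q+d/s=d/2$ and
$(q,s,d)\ne(2,\infty,2)$. We use the following case of the theorem of Keel and Tao
\cite[Theorem 1.2]{KT}. Let $V(t)$ be a unitary group on $L^2$ of a measure space,
with $\|V(t)\|_{L^1\to L^\infty}\le C_0|t|^{-d/2}$. Then for any Strichartz pairs
$(q,s)$ and $(q_1,s_1)$
\begin{equation}\label{str}
 \|V(t)u_0\|_{L^q_tL^s_x}\le C\|u_0\|_{L^2},\qquad
 \Big\|\int_0^tV(t-t')F(t')\,dt'\Big\|_{L^q_tL^s_x}
 \le C\|F\|_{L^{q_1'}_tL^{s_1'}_x},
\end{equation}
where $C$ depends only on $C_0$, $d$ and the exponents.

\begin{theorem}
i) The bound $\|S_h(t)\|_{L^1\to L^\infty}\le C|t|^{-d/2}$ and the estimates
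\eqref{str} with $V=S_h$ hold with constants independent of $h$.\\
ii) Let $\nu\in\R$, $q=2+4/d$ and $T<\infty$, and put
$Y=C([0,T];L^2)\cap L^q([0,T]\times\R^d)$. Let $u\in Y$ solve, in the Duhamel sense,
\[
 i\dot u=-\Delta_{\R^d}u+\nu|u|^{4/d}u,\qquad u(0)=u_0\in L^2(\R^d).
\]
Then the solutions of the scheme
\begin{equation}\label{scheme}
 i\dot u_h=\bL_hu_h+\nu|u_h|^{4/d}u_h,\qquad u_h(0)=P_hu_0,
\end{equation}
converge to $u$ in $Y$ as $h\to0$.
\end{theorem}

\begin{proof}
i) By Theorem \ref{lattice}, the norm of $e^{-it\bL_h}$ from $L^1$ to $L^\infty$ on
step functions is at most $Ch^{-d}|t/h^2|^{-d/2}=C|t|^{-d/2}$. This group is
conjugate to a unitary group by a multiplier that is bounded above and below
uniformly in $h$. Since $P_h$ is a contraction in every $L^s$, the estimates
\eqref{str} follow.

ii) The scheme \eqref{scheme} conserves $\sum_x|u_h(x)|^2\prod_j\mu_{x_j}$, so its
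solutions are global.

{\bf Step i)}. We show that $S_hu_0\to Su_0$ in $Y$ for every $u_0\in L^2$. By part
i), linearity and density, it suffices to consider products of functions of one
variable whose Fourier transforms belong to $C_0^\infty$.

First let $d=1$. Near $k=0$ we use $\theta$ as the variable. Then
$p=E(\theta)=c_*\theta^2+O(\theta^3)$ is analytic. By Proposition \ref{limit}, the
functions $B_n(\theta)=\al_{0n}/(\rho_0\rho_n)$ are analytic and uniformly bounded in
a fixed neighbourhood of $0$, and $B_n(0)=1$. The sequence
$\psi(n)=e^{in\theta}B_n(\theta)$ satisfies $L\psi=E(\theta)\psi$. Hence, for small $h$,
\[
 \psi_h(t,n)=\frac1{2\pi}\int e^{inh\xi}\,e^{-itE(h\xi)/(c_*h^2)}\,
 B_n(h\xi)\,\hat u_0(\xi)\,d\xi
\]
solves the linear scheme. For $0\le t\le T$ and $\xi$ in the support of $\hat u_0$,
the difference $e^{-itE(h\xi)/(c_*h^2)}B_n(h\xi)-e^{-it\xi^2}$ and its derivative in
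$\xi$ are $O(h)$, uniformly in $n$. One integration by parts gives
$|\psi_h(t,n)-S(t)u_0(hn)|\le Ch/(1+|hn|)$. Since $S(t)u_0$ is a Schwartz function,
the step function $\psi_h$ satisfies
\[
 |\psi_h(t,x)-S(t)u_0(x)|\le\frac{Ch}{1+|x|},\qquad0\le t\le T .
\]
For $d>1$ we take the product of such solutions. In all cases $\psi_h\to Su_0$ in
$Y$. By part i), $S_hu_0-\psi_h=S_h(u_0-\psi_h(0))\to0$ in $Y$ as well.

{\bf Step ii)}. Put $\cK_hF(t)=\int_0^tS_h(t-t')F(t')\,dt'$, and define $\cK$ in the
same way with $S$. The pairs $(q,q)$ and $(\infty,2)$ are Strichartz pairs, so these
operators are uniformly bounded from $L^{q'}([0,T]\times\R^d)$ to $Y$. For
$F\in L^1([0,T];L^2)$, Step i) and dominated convergence give
\[
 \|(\cK_h-\cK)F\|_Y\le\int_0^T\|(S_h-S)F(t')\|_Y\,dt'\to0 .
\]
By density, $\cK_hF\to\cK F$ in $Y$ for every $F\in L^{q'}$.

{\bf Step iii)}. Let $\cN(u)=\nu|u|^{4/d}u$. On any time interval H\"older's
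inequality gives
\begin{equation}\label{holder}
 \|\cN(u_h)-\cN(u)\|_{L^{q'}}\le
 C\big(\|u\|_{L^q}+\|u_h-u\|_{L^q}\big)^{4/d}\|u_h-u\|_{L^q}.
\end{equation}
By Duhamel's formula,
\begin{equation}\label{duh}
 u_h-u=(S_h-S)u_0-i(\cK_h-\cK)\cN(u)-i\cK_h\big(\cN(u_h)-\cN(u)\big).
\end{equation}
The first two terms tend to zero in $Y$. Put
$y_h(t)=\|u_h-u\|_{L^q([0,t]\times\R^d)}$. We divide $[0,T]$ into finitely many
intervals $[t_j,t_{j+1}]$ on which $\|u\|_{L^q}\le\ve_0$. If $y_h(t_j)\to0$, then
\eqref{holder} and \eqref{duh} give
\[
 y_h(t)\le o(1)+C\big(\ve_0+y_h(t)\big)^{4/d}y_h(t),\qquad t_j\le t\le t_{j+1}.
\]
We choose $\ve_0$ with $C(2\ve_0)^{4/d}\le1/2$. Since $y_h$ is continuous, it follows
that $y_h(t_{j+1})\to0$. By induction $y_h(T)\to0$. One more application of
\eqref{holder} and \eqref{duh} gives the convergence in $Y$.
\end{proof}

\end{document}
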